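\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\GG}{\mathbb G}
\newcommand{\bN}{\mathbb N}
\newcommand{\st}{{}^{*}}
\newcommand{\eq}{^{\mathrm{eq}}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Lab}{Lab}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\diam}{diam}

\title{Interpretations between curve graphs come from subsurfaces}
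\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be an orientable surface of finite type and complexity at least two, with curve graph $\C(S)$. We prove that the first order theory of $\C(S)$ is decidable, and that every formula is equivalent to a Boolean combination of existential formulae. The latter result is sharp, as the theory is not model complete. We then classify the interpretations between curve graphs of such surfaces. Every curve graph interpreted in $\C(S)$ is definably isomorphic to the curve graph of a subsurface of $S$, and both the subsurface and the isomorphism are unique. These results strengthen the quantifier elimination and interpretation rigidity theorems of Disarlo, Koberda and de la Nuez Gonz\'alez, and confirm their suggestion that interpretations have a topological origin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
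\tableofcontents

\section{Introduction}

This paper concerns the curve graph of a surface as a structure in the language of graphs. We study two things: the complexity of its definable sets, and the ways in which one curve graph can be built out of the definable sets of another. We write $S_{g,n}$ for the connected orientable surface of genus $g$ with $n$ punctures, and $\xi(S_{g,n})=3g-3+n$ for its complexity.

\subsection{Motivation: definability and topology}

Disarlo, Koberda and de la Nuez Gonz\'alez~\cite{DKN} showed that $\Th(\C(S))$ is $\omega$--stable, and that each formula is equivalent to a Boolean combination of $\forall\exists$--formulae. They also showed that, apart from finitely many surfaces, mutually interpretable curve graphs come from homeomorphic surfaces. Their discussion of this \textbf{interpretation rigidity} leaves the following open.

\begin{question}\label{q:main}
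Does every interpretation of one curve graph in another arise from a topological construction, such as an inclusion or a covering?
\end{question}

On the algorithmic side, Aougab, Biringer and Gaster~\cite{ABG} decide whether a finite graph is an induced subgraph of $\C(S)$, which amounts to deciding the existential sentences of the theory. In complexity one the curve graph is the Farey graph, whose theory was axiomatized by Mohammadi Khangheshlaghi and Tent~\cite{MT}.

\subsection{The main results}

\subsubsection{The theory of the curve graph}

Our first result removes one block of quantifiers from \cite[Theorem 1.4]{DKN}, and shows that one can go no further.

\begin{theorem}\label{thm:qe}
Suppose $\xi(S)\geq2$. Modulo $\Th(\C(S))$, every formula is equivalent to a Boolean combination of existential formulae. The theory is not model complete, so existential formulae alone do not suffice.
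\end{theorem}

\begin{theorem}\label{thm:dec}
If $\xi(S)\geq 2$ then $\Th(\C(S))$ is decidable.
\end{theorem}

Decidability passes to all graphs interpretable in $\C(S)$. By~\cite{DKN}, these include the pants graph, the arc graph and the flip graph. Unlike the algorithm of~\cite{ABG}, ours is obtained for each surface separately, and we make no claim of uniformity in $S$.

\subsubsection{The classification of interpretations}

An \textbf{essential subsurface} of $S$ is a component $Y$ of the complement of a possibly empty multicurve, with $\xi(Y)\ge1$. If $\xi(Y)\geq2$ then $\C(Y)$ is a subgraph of $\C(S)$ definable with parameters. We answer Question~\ref{q:main} by showing that there are no other interpretations.

\begin{theorem}\label{thm:int}
Suppose $\xi(S),\xi(\Sigma)\geq2$. Let $\Gamma$ be a graph interpreted in $\C(S)$, possibly with parameters, and suppose that $\Gamma\cong\C(\Sigma)$. Then there are an essential subsurface $Y\subseteq S$ and an isomorphism $\iota\colon\Gamma\to\C(Y)$ which is definable with parameters in $\C(S)$. The pair $(Y,\iota)$ is unique.
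\end{theorem}

This is analogous to Poizat's theorem that an infinite field interpreted in an algebraically closed field is definably isomorphic to it~\cite{Poizat}. It determines exactly which curve graphs interpret which.

\begin{corollary}\label{cor:int}
Suppose $S_{h,m}$ and $S_{g,n}$ have complexity at least two. Then $\C(S_{h,m})$ is interpretable with parameters in $\C(S_{g,n})$ if and only if
\[(h,m)=(g,n),\qquad\text{or}\qquad m\geq1,\quad h\leq g,\quad 2h+m\leq 2g+n,\]
possibly after changing $(h,m)$ by one of the exchanges $(0,5)\leftrightarrow(1,2)$, $(0,6)\leftrightarrow(2,0)$.
\end{corollary}

For example, the curve graph of a closed surface of genus at least three is not interpretable in that of any proper finite cover. Interpretation rigidity \cite[Theorem 1.9]{DKN} follows as well: mutual interpretability forces $\xi(\Sigma)=\xi(S)$, and hence $Y=S$.

\subsection{Ideas in the proofs, and their sources}

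We work with a version of the augmented Cayley graph of~\cite{DKN}. Our taut paths, convex sets, gate lemma, extension lemma and use of minimal retracts are modeled on the reduced words, weakly convex sets and incompressibility of that paper. Those notions come in turn from Tent~\cite{Tent} and Baudisch--Martin-Pizarro--Ziegler~\cite{BPZ}. We define everything through subsurface projections and prove what we need, so no result of~\cite{DKN} enters the proofs of the theorems above.

The main tool is a supply of explicit automorphisms. Projections divide a saturated model into \textbf{wings} around any subsurface $Y$, and a mapping class supported on $Y$ may be applied to one wing while the others stay fixed. The name and the picture are taken from Caprace's work on right-angled buildings~\cite{Caprace}. These automorphisms show that the elementary submodels are exactly the convex sets, and Theorems~\ref{thm:qe} and~\ref{thm:dec} follow from this.

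For Theorem~\ref{thm:int} we borrow two further ideas from~\cite{DKN}: to consider a type of maximal Morley rank, and to exploit the fact that certain definable sets consist of finitely many orbits of a Dehn twist. There they yield a superinjective map of curve graphs. We construct a definable map $\varphi\colon\Gamma\to\C(S)$, and use prime models and wings to show that near a generic point it is an isomorphism onto some $\C(Y)$. Connectivity of spherical shells in $\C(Y)$, due to Rafi--Schleimer~\cite{RS} and sharpened by Wright~\cite{Wright}, then makes this statement global.

\subsection{Guide to the paper}

Section~\ref{sec:back} lists the results we quote. Section~\ref{sec:frame} introduces paths and wings, and Section~\ref{sec:convex} describes the elementary submodels. Theorems~\ref{thm:qe} and~\ref{thm:dec} are proved in Section~\ref{sec:qe}. Section~\ref{sec:lines} prepares for the proof of Theorem~\ref{thm:int}, which occupies Section~\ref{sec:int}.

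\section{Background}\label{sec:back}

\subsection{Mapping class groups and curve graphs}

We use~\cite{FM} for basic facts. We write $T_\alpha$ for the Dehn twist about $\alpha$, and recall that $i(T_\alpha^n\beta,\beta)=|n|\,i(\alpha,\beta)^2$. Two curves \textbf{cross} if their intersection number is positive. High powers of the twists about two crossing curves generate a free group of rank two.

There are isomorphisms $\C(S_{1,2})\cong\C(S_{0,5})$ and $\C(S_{2,0})\cong\C(S_{0,6})$; see~\cite{Luo}. They match up the subgraphs $\C(Y)$ with $\xi(Y)\ge2$, since in complexity three the proper ones are the vertex links which are not joins. We therefore assume that $S$ and $\Sigma$ have complexity at least two and differ from $S_{1,2}$ and $S_{2,0}$. Then
\[G:=\Mod^{\pm}(S)=\Aut(\C(S))\]
by~\cite{Ivanov97,Korkmaz,Luo}, and similarly for $\Sigma$.

\begin{theorem}[Aramayona--Leininger~\cite{AL}]\label{thm:AL}
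Every finite set of curves lies in a finite subgraph $\delta\subset\C(S)$ such that each injective simplicial map $\delta\to\C(S)$ is the restriction of a unique element of $G$.
\end{theorem}

\begin{theorem}[Shackleton {\cite[Theorem 1]{Sh}}]\label{thm:Sh}
Suppose $\xi(\Sigma_1)=\xi(\Sigma_2)\geq2$, and neither surface is $S_{1,2}$ or $S_{2,0}$. Then every injective simplicial map $\C(\Sigma_1)\to\C(\Sigma_2)$ is induced by a homeomorphism.
\end{theorem}

By the isomorphisms above, such a map is an isomorphism in the excluded cases too.

\begin{theorem}[Wright {\cite[Theorem 1.1]{Wright}}]\label{thm:Wr}
Suppose $\xi(Y)\geq2$. For every vertex $v$ of $\C(Y)$ and every $r\ge0$, the vertices at distance $r$, $r+1$ or $r+2$ from $v$ span a connected subgraph.
\end{theorem}

We also use the following standard facts.
\begin{itemize}
\item The graph $\C(Y)$ is connected and hyperbolic. Pseudo-Anosov classes act loxodromically, and all others have bounded orbits~\cite{MM1}.
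\item The stabilizer of the attracting point of a pseudo-Anosov class is virtually cyclic. This is a consequence of the WPD property~\cite{BF}.
\item If a family of curves fills $Y$, then any group generated by nonzero powers of their twists contains a class that is pseudo-Anosov on $Y$~\cite{IvanovBook}.
\item Free abelian subgroups of $\Mod^\pm(\Sigma)$ have rank at most $\xi(\Sigma)$~\cite{BLM}.
\end{itemize}

\subsection{Model theory}

We refer to~\cite{TZ}. In a countable $\omega$--stable theory, prime models exist over all sets of parameters and are atomic over them. Over a model, a definable set contains only finitely many types of maximal Morley rank. We work freely with imaginaries, and $K\eq$ denotes the set of imaginaries of a model $K$. It is algebraically closed.

Consider the many-sorted structure whose sorts are the countable sets under discussion (curves, subsurfaces, groups, integers, and finite sequences of these), equipped with all relations. Fix an $\aleph_1$--saturated elementary extension whose reducts are strongly $\aleph_1$--homogeneous. A suitable special model will do~\cite[Section 10.4]{Hodges}. We write $\st A$ for the extension of a set or map $A$, and sometimes omit the star on maps. Original elements are \textbf{standard}, and sets definable with parameters in this large structure are \textbf{internal}. First order statements \textbf{transfer} between the two structures. In particular, induction over $\st\bN$ is valid for internal properties. An element of $\st\bN$ is \textbf{finite} if it is standard.

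\section{Framework}\label{sec:frame}

\subsection{Domains}

Realize curves as geodesics in a complete hyperbolic metric on $S$. A \textbf{domain} is an essential subsurface, or a curve $\beta$ regarded as an annulus with $\partial\beta=\beta$. Put $\rk Y=\xi(Y)$ in the first case and $\rk\beta=0$ in the second. A curve \textbf{cuts} a subsurface if it meets it, and cuts an annulus if it crosses it.

We write $Z\preceq Y$ if $Z$ is contained in $Y$ or is a curve of $\partial Y$. We write $Z\perp Y$ if the two domains can be isotoped apart. Thus a boundary curve $\beta$ of $Y$ satisfies both $\beta\preceq Y$ and $\beta\perp Y$. Incomparable domains with $Z\not\perp Y$ are \textbf{transverse}, and in this case some curve of $\partial Y$ cuts $Z$.

Let $G_Y\leq G$ be the pointwise stabilizer of the set of curves which do not cut $Y$. In particular $G_S=G$. The twists about the curves $\beta\preceq Y$ generate a finite index subgroup of $G_Y$. Choose a finite set $F_Y$ of curves not cutting $Y$ which has pointwise stabilizer $G_Y$, contains $\partial Y$, and fills each essential subsurface complementary to $Y$. Every $Z\not\preceq Y$ is cut by a curve of $F_Y$. For a curve $\beta$, the group $G_\beta$ fixes all curves in some essential subsurface, so it preserves orientation. Hence $\langle T_\beta\rangle$ is central and of finite index in $G_\beta$.

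Let $\pi_Y$ be the subsurface projection to $\C(Y)$, with the usual conventions for annuli and for complexity one~\cite{MM2}. If $\alpha$ and $\beta$ cut $Y$, then $\diam(\pi_Y\alpha\cup\pi_Y\beta)$ is bounded in terms of $i(\alpha,\beta)$ alone. Fix a finite set of curves $\mu$ filling $S$, and for $x,y\in G$ put
\[\rho_Y(x,y)=\diam\pi_Y(x\mu\cup y\mu).\]

\begin{lemma}\label{lem:axioms}
The following hold.
\begin{enumerate}
\item[(A1)] $G$ has finitely many orbits of domains, and $\preceq,\perp,\rk,G_Y,\rho_Y$ are equivariant. The relation $\preceq$ is a partial order on which $\rk$ is strictly increasing, and $\perp$ is symmetric. Each $\rho_Y$ is symmetric and satisfies the triangle inequality. The group $G_Y$ fixes $Y$ and every $W\perp Y$. If $Z\preceq Y$ then $G_Z\leq G_Y$, and $W\perp Y$ implies $W\perp Z$.
\item[(A2)] For each $h\in G$, the number $\rho_Y(1,h)$ is bounded independently of $Y$.
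\item[(A3)] For each $D$, the number $\rho_Z(1,t)$ is bounded over all $t\in G_D$ and $Z\not\preceq D$.
\item[(A4)] For each $D,D'$, the number $\rho_W(x,x')$ is bounded over all $x,x',W$ such that $xD\preceq x'D'$ and some $Z\preceq W$ is transverse to both $xD$ and $x'D'$.
\item[(A5)] For each $D$ there are a constant $C$ and a set $A\subseteq G_D$, the union of a finite set and finitely many groups $G_E$ with $E\prec D$, such that each $t\in G_D$ with $\rho_D(1,t)\leq n$ is a product of at most $Cn+C$ elements of $A$.
\item[(A6)] For each $D$ there is $h_D\in G_D$ with $\rho_D(1,h_D^n)\geq n$ for all $n\geq 1$.
\end{enumerate}
Moreover, $h_D$ can be taken in the group generated by the twists about curves $\beta\preceq D$.
\end{lemma}

\begin{proof}
Statement (A1) follows from the definitions, and (A2) from the bound on projections. For (A3), compare $\mu$ and $t\mu$ with a curve of $F_D$ cutting $Z$, which $t$ fixes. For (A4), the multicurves $x\partial D$ and $x'\partial D'$ do not cross, both cut $W$, and they have bounded intersection with $x\mu$ and $x'\mu$ respectively. For (A6), take a large power of a twist, or of a product of twists that is pseudo-Anosov on $D$.

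For annuli, (A5) holds because $G_D$ is virtually generated by a twist. Otherwise $G_D$ acts on the connected graph $\C(D)$ with finitely many orbits of edges. Let $v_1,\dots,v_q$ represent the orbits of vertices. Following a geodesic from $v_1$ to $tv_1$ writes $t$ as a product of $O(n+1)$ factors, each lying in a fixed finite set or stabilizing some $v_i$. The stabilizer of $v_i$ in $G_D$ is a finite union of sets $G_{E_1}\cdots G_{E_l}g$. Here the $E_j$ are $v_i$, the curves of $\partial D$, and the components of $D\setminus v_i$ other than pairs of pants.
\end{proof}

\subsection{Frames}\label{ss:frames}

Let $\M$ be the structure with universe $G$, with the functions $x\mapsto xh$ for $h\in G$, and with relations $R_D(x,y)$ saying that $x^{-1}y\in G_D$. We call its elements \textbf{frames}.

By Theorem~\ref{thm:AL}, the $G$--orbit of any finite tuple of curves is defined by an existential formula. Fix $\delta$ as in that theorem and identify $x\in G$ with the tuple $x\delta$. Then the set of frames, the functions $x\mapsto xh$, and the maps $x\mapsto x\gamma$ for $\gamma\in\C(S)$ are existentially definable in $\C(S)$. So is $R_D$, which says that $x\gamma=y\gamma$ for all $\gamma\in F_D$.

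Conversely, $\Stab_G(\gamma)$ is a finite union of sets $G_{E_1}\cdots G_{E_l}g$. So the relation $x\gamma=y\gamma$ is defined by a positive existential formula of $\M$. Since there are finitely many orbits of vertices and edges, this recovers $\C(S)$ as an imaginary sort of $\M$, and the two structures are bi-interpretable (cf.~\cite[Theorem 1.3]{DKN}).

Put $\GG=\st G$ and $\N=\st\M$. From now on, the words \emph{definable}, \emph{type}, \emph{algebraic} and \emph{automorphism} refer to $\N$ and its imaginaries, unless we say otherwise. Frames, curves and domains may be nonstandard, but the letters $D,E$ are reserved for standard domains, and $b,\gamma$ for standard curves. We write $\GG_Y\le\GG$ for the subgroup attached to a domain $Y$.

\subsection{Charts and paths}\label{ss:paths}

A \textbf{chart} is a coset $c=xG\subset\GG$. A domain $Y$ is \textbf{visible} from $c$ if $x^{-1}Y$ is standard. If a curve is visible from $c$, we also say that $c$ contains it. We identify a set of charts with its union. Define
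\[xG\sim_Y yG\iff\rho_Y(x,y)\text{ is finite},\qquad c\approx_Y c'\iff c\sim_W c'\text{ for all }W\succeq Y.\]
These are well-defined equivalence relations by (A2). Statements (A3)--(A5) give the following.
\begin{enumerate}
\item[(F1)] If $Y$ is visible from $c$ and $\tau\in\GG_Y$, then $Y$ is visible from $\tau c$, and $c\approx_Z\tau c$ for all $Z\not\preceq Y$.
\item[(F2)] If $Y\preceq Y'$ are visible from $c,c'$ respectively, and $Z$ is transverse to both, then $c\approx_Zc'$.
\item[(F3)] If $Y$ is visible from $c$, $c'\in\GG_Yc$ and $c\sim_Yc'$, then $c$ and $c'$ are joined by a path with all labels $\prec Y$.
\end{enumerate}
Here a \textbf{path} is a finite sequence of charts $c_0,\dots,c_k$ with \textbf{labels} $Y_1,\dots,Y_k$, where $Y_i$ is visible from $c_{i-1}$ and $c_i\in\GG_{Y_i}c_{i-1}$. Starting from any frame in one of its charts, we can lift the path to frames $x_i\in c_i$ with $R_{D_i}(x_{i-1},x_i)$ and $Y_i=x_{i-1}D_i=x_iD_i$. We call $D_1\cdots D_k$ the \textbf{word} of the lifted path.

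The \textbf{weight} of a path is the natural sum of the ordinals $\omega^{\rk Y_i}$. Any two charts are joined by a step with label $S$, so there is a least weight $w(c,c')$ of a path joining them. The $i$th step is \textbf{long} if $c_{i-1}\not\sim_{Y_i}c_i$. A path is \textbf{taut} if its steps are long and its labels are pairwise incomparable (so in particular distinct).

Paths can be changed in two ways without moving their endpoints. Two consecutive steps with comparable labels merge into one step with the larger label. Two consecutive labels $Y\perp Z$ can be exchanged, because $\GG_Y$ fixes $Z$ and $\GG_Z$ fixes $Y$, so these groups normalize each other.

\begin{lemma}\label{lem:taut}
Let $c_0,\dots,c_k$ be a path as above.
\begin{enumerate}[(a)]
\item If it is taut, then $c_j\approx_{Y_i}c_0$ for $j<i$, and $c_j\approx_{Y_i}c_k$ for $j\geq i$. Its labels form the set $\Lab(c_0,c_k)$ of maximal domains $W$ with $c_0\not\sim_Wc_k$.
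\item Suppose all steps are long, and $Y_i,Y_j$ is the only comparable pair among $Y_i,\dots,Y_j$. Then the smaller of the two is $\perp$ to all the labels between them.
\item The path is taut if and only if it has weight $w(c_0,c_k)$.
\item If the path is taut, then $Y_i$ is visible from $c_0$ if and only if $Y_i\perp Y_l$ for all $l<i$. In this case some taut path from $c_0$ to $c_k$ begins with $Y_i$, and
\begin{equation}\label{eq:drop}
w(d,c_k)<w(c_0,c_k)\quad\text{whenever } d\in\GG_{Y_i}c_0\text{ and }d\sim_{Y_i}c_k.
\end{equation}
\item If all steps are long, then the word determines whether the path is taut. If it is, then $Y_i$ is visible from $c_0$ exactly when $D_i\perp D_l$ for all $l<i$, and then $Y_i=x_0D_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (F1), only the $i$th step can change the $\approx_{Y_i}$--class, and it changes no $\sim_W$--class with $W\succ Y_i$. Also, $c_0\sim_Wc_k$ unless $W\preceq Y_i$ for some $i$.

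(b) Reversing the path if necessary, assume $Y_i\preceq Y_j$. If $i<l<j$ and $Y_l\not\perp Y_i$, then $Y_l$ is transverse to both $Y_i$ and $Y_j$. So $c_i\sim_{Y_l}c_{j-1}$ by (F2). This contradicts (a) for the taut path $c_i,\dots,c_{j-1}$.

(c) In a path of least weight all steps are long, by (F3). If two labels were comparable, we could take a closest such pair, make it consecutive using (b), and merge it. This would lower the weight. So the path is taut. All taut paths with given endpoints have the same weight by (a).

(d) If $Y_i\perp Y_l$ for all $l<i$, move $Y_i$ to the front. This shows that $Y_i$ is visible from $c_0$, and the new path is taut by (c). Conversely, suppose $Y_i$ is visible from $c_0$ and transverse to $Y_l$ with $l<i$. Then $c_0\sim_{Y_l}c_i$ by (F2), contrary to (a). For \eqref{eq:drop} we may assume $i=1$. Then (F3) joins $d$ to $c_1$ by a path with labels $\prec Y_1$.

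(e) If $D_i\perp D_{i+1}$ then $x_{i+1}D_i=x_iD_i$. By induction, $Y_i\perp Y_l$ for all $i<l<j$ if and only if $D_i\perp D_l$ for these $l$, and then $Y_i=x_{j-1}D_i$. In that case $Y_i\preceq Y_j$ if and only if $D_i\preceq D_j$. The same holds with the path reversed. Now apply (b) and (d).
\end{proof}

\subsection{Wings}\label{ss:wings}

A \textbf{$Y$--wing} is a class of $\approx_Y$. The group $\GG_Y$ fixes every $W\succeq Y$, so it permutes the $Y$--wings.

\begin{lemma}[Wing Lemma]\label{lem:wing}
Let $U$ be a union of $Y$--wings and let $\tau\in\GG_Y$. If $\tau U=U$, then left multiplication by $\tau$ on $U$ extends by the identity to an automorphism of $\N$. If $\tau U\cap U=\emptyset$, then so does the map which is $\tau$ on $U$ and $\tau^{-1}$ on $\tau U$.
\end{lemma}

\begin{proof}
The map commutes with right multiplication by $G$, and has an inverse of the same form. Suppose $R_D(x,y)$, and let $Z=xD$. If $Y\preceq Z$ then $\tau\in\GG_Z$, so the images of $x$ and $y$ stay in $\GG_Zx=x\GG_D$. If $Y\not\preceq Z$ then $x$ and $y$ lie in the same $Y$--wing by (F1), so they are multiplied by the same element.
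\end{proof}

Call a frame $y\in x\GG_D$ \textbf{free} over a set of charts $A$ if its $xD$--wing contains no chart of $A$. The coset $x\GG_D$ will be clear from context. If $A$ is finite, then (A6) and saturation give infinitely many free frames. Taking $\tau=y'y^{-1}$ in the Wing Lemma, we obtain the following.

\begin{corollary}\label{cor:free}
If $y,y'\in x\GG_D$ are free over $A$, then some automorphism fixes every frame of $A$ and sends $y$ to $y'$.
\end{corollary}

\section{Convex sets and their extensions}\label{sec:convex}

\begin{definition}
A nonempty set of charts $H$ is \textbf{convex} if, for all $c,c'\in H$ and each $Y\in\Lab(c,c')$ visible from $c$, there is $d\in H\cap\GG_Yc$ with $d\sim_Yc'$. It is \textbf{finite} if it has finitely many charts.
\end{definition}

A single chart is convex. We write $w(H,c)$ for the least weight of a path from a chart of $H$ to $c$.

\begin{lemma}\label{lem:inside}
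Any two charts $c,c'$ of a convex set $H$ are joined by a taut path in $H$. It may be chosen to begin with any given $Y\in\Lab(c,c')$ visible from $c$.
\end{lemma}

\begin{proof}
We induct on $w(c,c')$. If $c\neq c'$ then some label $Y$ is visible from $c$. Choose $d$ as in the definition with $w(d,c')$ minimal. By \eqref{eq:drop} and induction, there is a taut path in $H$ from $d$ to $c'$. Since $d\approx_Yc'$, it has no label $\succeq Y$. Put the long step from $c$ to $d$ in front of it.

If the result is not taut, let $Z$ be the first label with $Z\prec Y$. By Lemma~\ref{lem:taut}(b) and (d), $Z$ is visible from $d$. Convexity gives $d'\in H\cap\GG_Zd$ with $d'\sim_Zc'$. Then $d'\in\GG_Yc$, $d'\sim_Yc'$ and $w(d',c')<w(d,c')$, a contradiction.
\end{proof}

\begin{lemma}[Gate Lemma]\label{lem:gate}
Let $H$ be convex, and let $c_0,\dots,c_k$ be a path of weight $w(H,c_k)$ with $c_0\in H$. Then the $Y_i$--wing of $c_i$ contains no chart of $H\cup\{c_0,\dots,c_{i-1}\}$.
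\end{lemma}

\begin{proof}
The path is taut, so only the charts of $H$ are in question. Suppose $d\approx_{Y_i}c_i$ with $d\in H$ and $i$ minimal. Then $Y_i\in\Lab(c_0,d)$, so by Lemma~\ref{lem:inside} the domain $Y_i$ is visible from some $d'\in H$. If some $Y_l$ with $l<i$ were transverse to $Y_i$, then (F2) would give $d'\approx_{Y_l}c_i\approx_{Y_l}c_l$, against the minimality of $i$. So $Y_i$ is visible from $c_0$. By convexity there is $d''\in H\cap\GG_{Y_i}c_0$ with $d''\sim_{Y_i}d\sim_{Y_i}c_k$. Now \eqref{eq:drop} contradicts the choice of the path.
\end{proof}

\begin{lemma}[Extension Lemma]\label{lem:ext}
Every finite set of charts lies in a finite convex set.
\end{lemma}

\begin{proof}
Let $H$ be finite and convex, and let $c\notin H$. By induction on $w(H,c)$, it suffices to enlarge $H$ so as to contain the chart $c_1=\tau c_0$ of a path as in Lemma~\ref{lem:gate}. Here $\tau\in\GG_Y$ and $Y=Y_1$. Put
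\[\mathcal O=\{Z: Z\perp Y,\ Z\not\succeq Y\},\qquad P=\{d\in H: d\sim_Wc_0\text{ for all }W\notin\mathcal O\}.\]
The set $\mathcal O$ is downward closed. By (F1), a step in $H$ with label in $\mathcal O$ cannot leave $P$. So $P$ is convex, and hence so is $\tau P$. If $d\in P$ then $\Lab(c_0,d)\subseteq\mathcal O$, so $Y$ is visible from $d$. Also $\tau d\approx_Yc_1$, so the $Y$--wing of $\tau d$ misses $H$.

We claim that $H\cup\tau P$ is convex. Let $e\in H$, $d\in P$ and $Z\in\Lab(e,\tau d)$. Some member of $\Lab(e,\tau d)$ is $\succeq Y$, so $Z\not\prec Y$.

Suppose first that $Z\neq Y$. Then $\tau d\approx_Zd$ and $Z\in\Lab(e,d)$. If $Z$ is visible from $e$, the convexity of $H$ provides the required chart. Suppose $Z$ is visible from $\tau d$. It is also visible from some $e'\in H$ by Lemma~\ref{lem:inside}. Since $e'\not\approx_Y\tau d$, (F2) shows that $Z$ is not transverse to $Y$. So $Z\succ Y$ or $Z\in\mathcal O$. In both cases $\tau Z=Z$, so $Z$ is visible from $d$, and there is $d'\in H\cap\GG_Zd$ with $d'\sim_Ze$. The required chart is $d'$ if $Z\succ Y$, and $\tau d'\in\tau P$ if $Z\in\mathcal O$.

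Now suppose $Z=Y$, so that $e\sim_Wd$ for all $W\succ Y$. Starting from $\tau d$, we need a chart of $H\cap\GG_Yd$ which is $\sim_Ye$. Either $d$ is one, or $Y\in\Lab(d,e)$ and convexity provides one. Finally, suppose $Y$ is visible from $e$. Choose $e'\in H\cap\GG_Ye$ with $w(e',d)$ minimal. No member of $\Lab(e',d)$ is $\succ Y$, and none is transverse to $Y$ by (F2). So each is $\preceq Y$ or in $\mathcal O$. The first label $\preceq Y$ on a taut path would be visible from $e'$, and then convexity and \eqref{eq:drop} would contradict minimality. Hence $\Lab(e',d)\subseteq\mathcal O$, so $e'\in P$, and $\tau e'$ is the required chart.
\end{proof}

\begin{theorem}\label{thm:elem}
The elementary submodels of $\N$ are exactly the convex sets.
\end{theorem}

\begin{proof}
Let $H$ be convex. We apply the Tarski--Vaught test to a consistent formula $\psi(v)$ with parameters in a finite set of charts $A\subseteq H$. Choose a solution $y$ with $w(H,yG)$ minimal, and suppose $y\notin H$. Let $R_D(x,y)$ be the last step of a path of that weight from $H$ to $y$. By Lemma~\ref{lem:gate} and Corollary~\ref{cor:free}, all frames of $x\GG_D$ that are free over $A$ satisfy $\psi$.

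Pick one frame in each chart of $A$. By saturation there is $n\in\bN$ such that $\psi$ holds for every frame of $x\GG_D$ at $\rho_{xD}$--distance greater than $n$ from all of these. By (A6), some $xh_D^j$ with $j\in\bN$ is such a frame. It lies in the chart $xG$, which contradicts the choice of $y$.

Conversely, let $H$ be an elementary submodel, let $c,c'\in H$, and let $Y\in\Lab(c,c')$ be visible from $c$. Lift a taut path from $c$ to $c'$ beginning with $Y$. The existence of a path with the same end frames and the same word is a first order statement, so there is one in $H$. It is taut by Lemma~\ref{lem:taut}(c), and its second chart is the one required.
\end{proof}

The first part of the next corollary is due to~\cite{DKN}.

\begin{corollary}\label{cor:prime}
The following hold.
\begin{enumerate}[(a)]
\item The theory of $\M$ is $\omega$--stable.
\item Let $K_0$ be finite and convex, let $e$ be an imaginary, and let $K$ be prime over $K_0e$. Then $K$ is finite and convex. If $e'\in K\eq$ has the same type as $e$ over $K_0$, then some automorphism of $K$ over $K_0$ sends $e$ to $e'$.
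\item Let $K$ be finite and convex, $A\subseteq K\eq$ and $e\notin\acl(A)$. Then $K$ has a conjugate $K'$ over $A$ with $e\notin (K')\eq$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) By Lemma~\ref{lem:ext}, it is enough to count types over a countable convex set $H$. For a frame $y$, choose a lifted path $x_0,\dots,x_k=y$ of least weight from $H$. We claim that $x_0$ and the word determine the type of $y$ over $H$. Let $x_0',\dots,x_k'$ be another such path with the same word, and with $x'_j=x_j$ for $j<i$. By Lemma~\ref{lem:gate} and Corollary~\ref{cor:free}, an automorphism fixing $H$ and these frames sends $x_i'$ to $x_i$. It preserves words and weights, so we can continue inductively.

(b) The model $K$ embeds elementarily in a finite convex set, so it is finite. The elementary map $K_0e\to K_0e'$ extends to an elementary embedding $K\to K$. This sends distinct charts onto distinct charts, so it is surjective.

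(c) The set $K\eq$ is countable, so some conjugate of $e$ over $A$ lies outside it. Apply an automorphism over $A$ taking that conjugate to $e$.
\end{proof}

\section{Quantifier elimination and decidability}\label{sec:qe}

\subsection{Homomorphisms}

Let $H$ be convex. A \textbf{homomorphism} $f\colon H\to\N$ is a map of frames which commutes with right multiplication by $G$ and preserves each $R_D$. It sends paths to paths with the same word, so $w(fc,fc')\leq w(c,c')$ by Lemma~\ref{lem:inside}. It also acts on the curves of $H$ by $f(x\gamma)=f(x)\gamma$, because $H$ is an elementary submodel and the relation $x\gamma=y\gamma$ is positive existential.

Suppose $H$ is finite. A \textbf{basis} is a tuple $\bar y$ with one frame in each chart. For each pair of charts $y_iG,y_jG$ joined by a long step, choose one relation
\begin{equation}\label{eq:rel}
R_D(y_i,y_ju),\qquad u\in G,
\end{equation}
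expressing this step. We call these finitely many relations the \textbf{diagram} of $\bar y$.

\begin{lemma}\label{lem:hom}
Let $H$ be a finite convex set with basis $\bar y$.
\begin{enumerate}[(a)]
\item If $\bar z$ satisfies the diagram of $\bar y$, then $y_ig\mapsto z_ig$ is a homomorphism.
\item A homomorphism which sends long steps to long steps is elementary.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an observation. Let $x_0,\dots,x_k$ be a taut path with word $D_1\cdots D_k$, and let $g\in G$. Then
\begin{equation}\label{eq:reflect}
R_D(x_0,x_kg)\iff D_1,\dots,D_k\preceq D\text{ and }g\in G_D.
\end{equation}
Indeed, if $R_D(x_0,x_kg)$ then all labels are $\preceq x_0D$ by (F1). Inductively $D_i\preceq D$ and $x_i\in x_0\GG_D$, and so $g\in G_D$. The converse holds for any path.

(a) By \eqref{eq:reflect} and Lemma~\ref{lem:inside}, it suffices to preserve each relation $R_E(y_ig,y_jg')$ that expresses a long step. Compare it with \eqref{eq:rel}. The label of the step is unique, so $gE=D$, and then $u^{-1}g'g^{-1}\in G_D$. Given these two facts, the relation follows from \eqref{eq:rel} for any tuple.

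(b) Such a map $f$ sends taut paths to taut paths by Lemma~\ref{lem:taut}(e). So it is injective, and by \eqref{eq:reflect} it is an isomorphism onto $f(H)$. Let $c=xG$ and $c'$ be charts of $H$. By Lemma~\ref{lem:taut}(e) again, a member of $\Lab(fc,fc')$ visible from $fc$ has the form $f(x)D$ with $xD\in\Lab(c,c')$. Take a taut path in $H$ from $c$ to $c'$ beginning with $xD$. Its image is taut and begins with $f(x)D$. Thus $f(H)$ is convex, and $f$ is an isomorphism between elementary submodels.
\end{proof}

\subsection{Existential types}

\begin{proof}[Proof of Theorem~\ref{thm:qe}]
Let $\bar\alpha,\bar\alpha'$ be finite tuples of curves in $\N$ satisfying the same existential formulae of the language of graphs. By compactness, it suffices to show that they have the same type. Choose finite convex sets $H,H'$ containing $\bar\alpha,\bar\alpha'$ respectively, with $H$ having as few charts as possible.

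Write each entry of $\bar\alpha$ as $y_i\gamma$, where $\bar y$ is a basis of $H$. By Subsection~\ref{ss:frames}, the existence of frames satisfying these equations and the diagram of $\bar y$ is an existential property of $\bar\alpha$. So it holds for $\bar\alpha'$, with witnesses in the elementary submodel $H'$. This gives a homomorphism $f\colon H\to H'$ with $f(\bar\alpha)=\bar\alpha'$. In the same way we get $f'\colon H'\to H$ with $f'(\bar\alpha')=\bar\alpha$.

Some positive power $\epsilon$ of $f'f$ is idempotent on the finite set of charts. So $\epsilon$ preserves each chart of $H_0=\epsilon(H)$. We claim that $H_0$ is convex. Let $c,c'\in H_0$. On $c$, the map $\epsilon$ is left multiplication by some $g\in\GG$. A taut path in $H$ from $c$ to $c'$ beginning with $Y$ is sent to a path in $H_0$ beginning with $gY$. The image has the same end charts and weight, so it is taut. Thus $g$ injects the finite set of members of $\Lab(c,c')$ visible from $c$ into itself. Each of them therefore begins a taut path in $H_0$, which proves the claim.

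Since $H_0$ contains $\bar\alpha$, we have $H_0=H$. Hence $w(c,c')=w(\epsilon c,\epsilon c')\leq w(fc,fc')$ for all $c,c'\in H$. By Lemma~\ref{lem:taut}(c), $f$ sends long steps to long steps. So $f$ is elementary, and $\bar\alpha,\bar\alpha'$ have the same type.

It remains to find an embedding between models which is not elementary. If $\rho_S(1,x)$ is infinite then $H=G\cup xG$ is convex. Its curves form two copies of $\C(S)$ at infinite distance from each other. Choose standard curves $b_1,b_2,b_3$ with $b_1$ at distance $3$ and $b_3$ at distance $6$ from $b_2$. Let $t_i$ be an infinite power of $T_{b_i}$, and put $y=t_1t_2t_3$. This gives a taut path from $G$ to $yG$ whose labels $b_1$, $t_1b_2$, $t_1t_2b_3$ are at pairwise distance at least $3$.

Every curve cuts at least two of these labels. So for standard $\gamma,\gamma'$, some label is cut by both $\gamma$ and $y\gamma'$. Their projections to it are infinitely far apart, and so $\gamma$ and $y\gamma'$ cross. Therefore $\gamma\mapsto\gamma$, $x\gamma\mapsto y\gamma$ embeds the graph of $H$ as an induced subgraph of $\st\C(S)$. It is not elementary, since $\gamma$ and $y\gamma$ are at finite distance.
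\end{proof}

\subsection{Decidability}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Fix a finite generating set of $G$ and representatives $D_1,\dots,D_q$ for the orbits of domains. It suffices to decide $\Th(\M)$ in the finite language given by these, from which the other symbols are definable.

We write down a theory $T_0$ describing a group acting on a set of domains. It has constants for the generators and the $D_i$, and predicates for $\preceq$, $\perp$, $\rk Y=r$, $t\in G_Y$ and $\rho_Y(x,y)\leq n$. Its axioms are as follows.
\begin{itemize}
\item Statement (A1), with the $D_i$ representing all orbits.
\item Statement (A2) for the generators, and (A3)--(A6) for the $D_i$, with fixed correct choices of the bounds and of $C$, $A$ and $h_D$.
\item All true statements $g=1$, $g\neq1$, $g\in G_{D_i}$, $g\notin G_{D_i}$, for words $g$ in the generators.
\end{itemize}
The first two items are computable schemes depending on finitely much data. The third is computable because $G$ has solvable word problem, and $g$ fixes $\gamma$ if and only if $gT_\gamma g^{-1}=T_\gamma^{\pm1}$.

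Consider any $\aleph_1$--saturated model of $T_0$. The constants generate a copy of $G$, on which the induced structure is $\M$. Equivariance and the triangle inequality extend (A2)--(A6) to all elements of $G$ and all $G$--translates of the $D_i$. Subsections~\ref{ss:paths} and~\ref{ss:wings}, Lemmas~\ref{lem:inside} and~\ref{lem:gate}, and Theorem~\ref{thm:elem} use only these statements and saturation. So the chart $G$ is an elementary substructure of the group sort, in the language of $\M$. Consequently every sentence true in $\M$ is a theorem of the consistent theory $T_0$. To decide a sentence, search for a proof of it or of its negation.
\end{proof}

\section{Twist lines and rays}\label{sec:lines}

\subsection{Twist lines}

A \textbf{twist line} is a coset $J=x\GG_b$, where $b$ is a standard curve. Its \textbf{core} is the curve $xb$.

\begin{lemma}\label{lem:line}
Twist lines are strongly minimal. Suppose the twist lines $J,J'$ meet a finite convex set $K$, and that $y\in J\setminus K$ and $y'\in J'\setminus K$ satisfy $y'\in\acl(Ky)$. Then $J$ and $J'$ have the same core. If $J=J'$, then $y'\in yG$.
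\end{lemma}

\begin{proof}
Each frame of $J\setminus K$ is joined to $K$ by a path of weight one, so it is free over $K$ by the Gate Lemma. So all these frames have the same type over $K$. Hence a $K$--definable subset of $J$, or else its complement, lies in the countable set $K$ and is finite by saturation. Since $K$ can be enlarged to contain any given parameters, $J$ is strongly minimal.

Let $\beta,\beta'$ be the cores. By Corollary~\ref{cor:free}, $y'$ is not free over $K\cup\{yG\}$, so $yG\approx_{\beta'}y'G$. If $\beta\neq\beta'$, then (F1) puts a chart of $K$ in this wing, which is impossible. If $J=J'$ then $yG=y'G$ by (F3), since no domain is $\prec\beta$.
\end{proof}

We say that a twist line is \textbf{linked} to a definable set of imaginaries $B$ if there is a definable finite-to-finite correspondence between a cofinite subset of the line and a subset of $B$.

\begin{lemma}\label{lem:linked}
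Every infinite definable set $B$ has a twist line linked to it.
\end{lemma}

\begin{proof}
Choose $e\in B$ which is not algebraic over a finite convex set defining $B$. It becomes algebraic after finitely many frames are added. Adding them one at a time and using Corollary~\ref{cor:prime}(c), we find a finite convex $K$ defining $B$, and a frame $y$, with
\[e\in\acl(Ky)\setminus K\eq.\]
Take such a pair with $w(K,yG)$ minimal. A path of this weight has one step. For if it had more, its penultimate frame $y'$ would satisfy $e\notin\acl(Ky')$, and we could enlarge $K$ to contain $y'$ while still avoiding $e$. So $y\in x\GG_D$ is free over $K$, for some $x\in K$. If $D$ is an annulus, then $e$ and $y$ are interalgebraic over $K$ by strong minimality, and we are done.

Suppose $D$ is not an annulus. Let $F$ be a $K$--definable function whose value at $y$ is the finite set of conjugates of $e$ over $Ky$. For each standard curve $b\preceq D$, all frames of $y\GG_b$ lie in the $xD$--wing of $y$, so they have the same type over $K$. If $F$ has finite fibers on one of these lines, then that line is linked to $B$. Here an element of $B$ lying in $F(y')$ for cofinitely many $y'$ should be discarded from the correspondence, and there are only finitely many such elements.

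Otherwise $F$ is constant on a cofinite part of each line $y\GG_b$. Then $F(y'T_b)=F(y')$ for one, and hence for every, $y'\in x\GG_D$ that is free over $K$. So $F(yh_D^n)=F(y)$ for all $n\in\bN$. By saturation, $F$ takes the value $F(y)$ at one frame free over $K\cup\{yG\}$, and hence at all of them. The same is true for every conjugate $y''$ of $y$ over $K$. A frame free over $K\cup\{yG,y''G\}$ shows that $F(y'')=F(y)$. So $F(y)$ is definable over $K$, and $e\in K\eq$, a contradiction.
\end{proof}

\subsection{Iterating an automorphism}

\begin{lemma}\label{lem:liminf}
Let $h\in G$ fix $D$, and let $h'\in hG_D$. There is a constant $C$ such that for all $t\in G_D$,
\[\liminf_{n\to\infty}\rho_D(h^n,th'^n)\geq\rho_D(1,t)-C.\]
\end{lemma}

\begin{proof}
Suppose $D$ is an annulus. Then $G_D$ is finite-by-cyclic, so it has finitely many automorphisms, and some $h^k$ with $k\geq1$ centralizes it. Write $h'^k=h^kg$ with $g\in G_D$. For $n=kq+r$ with $0\leq r<k$, the quantity in question is $\rho_D(h^r,tg^qh'^r)$. If $g$ has infinite order, this tends to infinity. Otherwise it is within a uniform constant of $\rho_D(1,t)$.

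Suppose $D$ is not an annulus. If $h$ and $h'$ both have bounded orbits in $\C(D)$, use the triangle inequality. If exactly one does, the limit is infinite. So assume that both are loxodromic and that the lower limit is finite. Then $h$ and $th't^{-1}$ have the same attracting point and the same stable translation length. The stabilizer of that point acts on $\C(D)$ through a virtually cyclic group, in which only finitely many elements have these two properties. So there is $k\geq1$, independent of $t$, such that $h^k$ and $th'^kt^{-1}$ agree on $\C(D)$. The sequence is then $k$--periodic, and its first $k$ terms are within a uniform constant of $\rho_D(1,t)$.
\end{proof}

\begin{lemma}[Ray Lemma]\label{lem:ray}
Let $K$ be a finite convex set with basis $\bar y$. Let $\sigma$ be an automorphism of $K$ preserving each chart, and write $\sigma(y_i)=y_ih_i$. Then $\bar y\bar h^n=(y_ih_i^n)_i$ has the same type as $\bar y$ for all sufficiently large $n\in\st\bN$.
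\end{lemma}

\begin{proof}
Consider a relation \eqref{eq:rel} of the diagram. Put $t=y_i^{-1}y_ju\in\GG_D$, $h=h_i$ and $h'=u^{-1}h_ju$. Applying $\sigma$ gives $h^{-1}th'\in\GG_D$. This is a step of the same weight between the same charts, so it has the same label. Hence $hD=D$, and so $h'\in hG_D$. By transfer, $h^{-n}th'^n\in\GG_D$ for all $n\in\st\bN$. Thus $\bar y\bar h^n$ satisfies the diagram. As $\rho_D(1,t)$ is infinite, the transfer of Lemma~\ref{lem:liminf} shows that the step is long for all large $n$. Now apply Lemma~\ref{lem:hom}.
\end{proof}

\section{Interpretations between curve graphs}\label{sec:int}

Let $\Gamma$ be as in Theorem~\ref{thm:int}. Identify it with $\C(\Sigma)$, and put $\Lambda=\Aut(\Gamma)$. Apply Subsection~\ref{ss:frames} to $\Sigma$. The set $\st\Lambda$ of frames of $\st\Gamma$ becomes a definable set of imaginaries of $\N$. The maps $m\mapsto m\lambda$ and $m\mapsto ma$, for $\lambda\in\Lambda$ and $a\in\Gamma$, are definable. So is the partition of $\st\Lambda$ into the cosets
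\[L(m,a)=m\,\st\Lambda_a,\]
where $\Lambda_a$ is the group attached to the annulus $a$ in $\Sigma$.

All parameters involved lie in the chart $G$. In this section, types and algebraic closures are taken over $G$, convex sets contain $G$, and automorphisms fix $G$ pointwise. The letters $a,a',a''$ denote standard vertices of $\Gamma$.

\subsection{A definable map between the graphs}

The next lemma uses that $\Gamma$ is isomorphic, and not merely elementarily equivalent, to $\C(\Sigma)$.

\begin{lemma}\label{lem:rankone}
Each set $L=L(m,a)$ has Morley rank one, and all twist lines linked to it have the same core. Suppose $J$ is linked to $L$, and that the finite convex set $K_0$ meets $J$ and defines $L$ and the correspondence. Then each element of $L\setminus K_0\eq$ is interalgebraic over $K_0$ with a frame of $J\setminus K_0$.
\end{lemma}

\begin{proof}
Such $J$ and $K_0$ exist by Lemma~\ref{lem:linked}. Let $q$ be any type over $K_0$ of maximal Morley rank in $L$. Right multiplication by $\Lambda_a$ permutes the finitely many such types, so some $T_a^k$ with $k\geq1$ fixes $q$. Let $e$ realize $q$, and let $K$ be prime over $K_0e$. By Corollary~\ref{cor:prime}(b), there is an automorphism $\sigma$ of $K$ over $K_0$ with $\sigma(e)=eT_a^k$. Passing to a power, we may assume that $\sigma$ preserves each chart.

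Use the notation of the Ray Lemma, noting that $h_i=1$ on the charts of $K_0$. Write $e=f(\bar y)$ with $f$ definable over $K_0$. The formula $f(\bar v\bar h)=f(\bar v)T_a^k$ holds for $\bar y$. So for all large $n\in\st\bN$, the element $e_n=f(\bar y\bar h^n)$ realizes $q$, and $e_{n+1}=e_nT_a^k$. By internal induction, $q$ is realized at every point of some ray $\{e'T_a^{kn}:n\in\st\bN\}$. Using $\sigma^{-1}$, the same is true of some ray $\{e''T_a^{-kn}:n\in\st\bN\}$.

The subgroup $\langle T_a^k\rangle$ is central and of finite index in $\Lambda_a$. So finitely many right $\Lambda_a$--translates of these two rays cover all of $L$ except an internally finite set. The subset $B\subseteq L$ corresponding to $J$ is internally infinite, since the correspondence has bounded fibers. So $B$ contains a realization of a translate of $q$. As $B$ has Morley rank one, so do $q$ and $L$. Moreover, each realization of $q$ is interalgebraic over $K_0$ with a frame of $J\setminus K_0$. This applies to every nonalgebraic type in $L$, since all of them have maximal rank.

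Given two linked lines, choose $K_0$ suitable for both. A single element of $L\setminus K_0\eq$ is then interalgebraic with a frame on each. Their cores agree by Lemma~\ref{lem:line}.
\end{proof}

Let $\beta(m,a)$ be this common core. For fixed $a$, the condition $\beta=\beta(m,a)$ is a countable disjunction of formulae. Each disjunct specifies a standard curve $b$, a formula for the correspondence, and a bound on its fibers and on the omitted part of the line. By saturation, finitely many disjuncts cover all $m$. So $\beta(m,a)$ is a definable function of $m$.

For $\lambda\in\Lambda$ we have $L(m\lambda,a)=L(m,\lambda a)\lambda$, so $\beta(m\lambda,a)=\beta(m,\lambda a)$. Hence for standard $m$, the curve $\beta(m,a)$ depends only on $ma$. Since $\Lambda$ has finitely many orbits of vertices, we obtain a map
\[\varphi\colon\Gamma\to\C(S),\qquad\varphi(ma)=\beta(m,a),\]
definable over $G$. The displayed identity persists in $\N$.

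\subsection{A generic frame}

For the rest of the existence proof, fix a type $p$ over $G$ of maximal Morley rank in $\st\Lambda$. Its stabilizer $\Lambda^0$ has finite index in $\Lambda$. Fix a realization $m$ of $p$ and a model $K$ prime over $Gm$, and put
\[\Phi(a)=\varphi(ma)\qquad(a\in\Gamma).\]
By Corollary~\ref{cor:prime}(b), the automorphisms $\sigma$ of $K$ with $\sigma(m)\in m\Lambda$ form a group which maps onto $\Lambda^0$. Those which preserve each chart therefore map onto a finite index subgroup $\Lambda^1\leq\Lambda^0$.

\begin{lemma}\label{lem:isolated}
For every $a\in\Gamma$ and every $\lambda\in\st\Stab_{\Lambda^0}(a)$, the frame $m\lambda$ realizes $p$.
\end{lemma}

\begin{proof}
Let $K'\subseteq K$ be prime over $G\cup\{ma\}$. It is a union of charts, so it is preserved by the automorphisms defining $\Lambda^1$. Hence $m\lambda a\in(K')\eq$ for all $\lambda\in\Lambda^1$. Some finite subset of $\Lambda^1a$ fills $\Sigma$ and so has finite stabilizer. Thus $m$ is algebraic over $K'$, and lies in $(K')\eq$.

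It follows that the type of $m$ over $G\cup\{ma\}$ is isolated. Its set of realizations is definable. It is closed under right multiplication by the finitely generated group $\Stab_{\Lambda^0}(a)$. Internal induction on word length finishes the proof.
\end{proof}

\begin{lemma}\label{lem:twist}
For each $a$ there are standard nonzero powers $s_a$ of $T_a$ and $t_a$ of $T_{\Phi(a)}$, and a $t_a$--invariant $\Phi(a)$--wing $U_a$ not containing $G$, with the following property. The automorphism $\theta_a$ which is $t_a$ on $U_a$ and the identity elsewhere satisfies $\theta_a(m)=ms_a$.
\end{lemma}

\begin{proof}
Infinitely many frames of $L=L(m,a)$ realize $p$, so $m$ is not algebraic over the imaginary coding $L$. By Corollary~\ref{cor:prime}(c), we can choose $J=x\GG_b$ and $K_0$ as in Lemma~\ref{lem:rankone} with $m\notin K_0\eq$. Then $m$ is interalgebraic over $K_0$ with some $y\in J\setminus K_0$. Let $U_a$ be the $\Phi(a)$--wing of $y$. It misses $K_0$, and it is preserved by $T_{\Phi(a)}=yT_b^{\pm1}y^{-1}$. Let $\theta$ act by this twist on $U_a$ and trivially elsewhere.

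Since $L$ has finitely many nonalgebraic types over $K_0$, some automorphism $\sigma$ over $K_0$ sends $m$ to $mT_a^k$, with $k\geq1$. By Lemma~\ref{lem:line}, $\sigma(y)\in yG_b$. Replacing $\sigma$ by a power, we have $\sigma(y)=\theta^j(y)$ for some integer $j$. Then $\theta^{-jn}\sigma^n$ fixes $K_0y$ for all $n\in\bN$, so $\theta^{-jn}(m)T_a^{kn}$ takes only finitely many values. Comparing two equal values gives $\theta^{jl}(m)=mT_a^{kl}$ for some $l\geq1$. In particular $j\neq0$.
\end{proof}

Since $\varphi$ is definable, we have $\theta_a\Phi(a')=\Phi(s_aa')$ for all $a,a'$.

\begin{lemma}\label{lem:embed}
There are a chart $c=xG$ of $K$, a standard essential subsurface $D$, and an injective simplicial map $\Phi_0\colon\Gamma\to\C(D)$ whose image fills $D$, such that $\Phi=x\Phi_0$. For all $a$, we have $c\in U_a$ and $t_a\Phi=\Phi s_a$.
\end{lemma}

\begin{proof}
Let $a,a'$ cross, and suppose that $\Phi(a),\Phi(a')$ do not. Then $t_a$ and $t_{a'}$ commute, so the orbit of any frame under $\langle\theta_a,\theta_{a'}\rangle$ grows polynomially in word length. The same is then true for $m$, which is definable from finitely many frames. But the orbit $m\langle s_a,s_{a'}\rangle$ grows exponentially. So $\Phi$ sends crossing curves to crossing curves.

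Again let $a,a'$ cross. Then $s_aa'$ crosses $a'$, so $\theta_a$ moves $\Phi(a')$. Therefore
\begin{equation}\label{eq:inwing}
\text{every chart containing $\Phi(a')$ lies in $U_a$.}
\end{equation}
Thus $t_a^n\Phi(a')=\Phi(s_a^na')$ for $n\in\bN$. These curves belong to $K$, so two of them lie in a common chart and have finite intersection number. Hence $i(\Phi(a),\Phi(a'))$ is finite.

There are finitely many $G$--orbits of tuples of curves of given length with bounded intersection numbers. So any finite set of curves with finite intersection numbers lies in a chart. Now let $a,a'$ be disjoint, and choose $a''$ crossing both. A chart containing $\Phi(a')$ and $\Phi(a'')$ lies in $U_a$, by \eqref{eq:inwing}. Since $\theta_a$ fixes $\Phi(a')$, so does $t_a$. Hence $i(\Phi(a),\Phi(a'))=0$. For any two distinct vertices of $\Gamma$, some vertex crosses exactly one of them, so $\Phi$ is injective.

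The crossing relation connects $\Gamma$, so $\Phi(\Gamma)$ fills a connected subsurface $Y$, and a finite subset already fills it. This subset lies in a chart $xG$, which by elementarity we may take in $K$. So $Y=xD$ with $D$ standard. Each $x^{-1}\Phi(a)$ is a curve in $\st\C(D)$ having finite intersection with a finite standard set filling $D$, and is therefore standard. The final assertions follow from \eqref{eq:inwing}.
\end{proof}

Put $Y=xD$, and let $U$ be the $Y$--wing of $c$.

\begin{lemma}\label{lem:samewing}
For every $a$, we have $U\cap K=U_a\cap K$. In particular, $U$ does not contain $G$.
\end{lemma}

\begin{proof}
Since $\Phi(a)\preceq Y$, we have $U_a\subseteq U$. Let $d$ be a chart of $K$ outside $U_a$. Then $\Phi(a)\preceq V$ for some $V\in\Lab(c,d)$.

Some word $g$ in the twists $t_{a'}$ is pseudo-Anosov on $Y$. The same word $\lambda$ in the $s_{a'}$ satisfies $g\Phi=\Phi\lambda$. Passing to a power, we may assume $\lambda\in\Lambda^1$. Let $\sigma$ be an automorphism of $K$ which preserves each chart and sends $m$ to $m\lambda$. It permutes the taut paths in $K$ from $c$ to $d$, and it preserves each definable relation $\beta\preceq zE$ between a curve $\beta$ and a frame $z$. So each curve $\sigma^n\Phi(a)=g^n\Phi(a)$ is $\preceq$ some member of the finite set $\Lab(c,d)$. One member then contains two of these curves which together fill $Y$. That member is $\succeq Y$, so $d\notin U$.
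\end{proof}

\subsection{Surjectivity}

Choose a basis $(\bar y,\bar z)$ of $K$, where $\bar y$ lists the frames in $U$, and $\bar z$ includes the frame $1$. Write $m=f(\bar y,\bar z)$ with $f$ definable over $G$. For $g\in\GG_D$ put
\[\tilde g=xgx^{-1}\in\GG_Y,\qquad\Psi(g)=f(\tilde g\bar y,\bar z).\]
The map $\Psi$ is internal, after extending $f$ to a total function.

Call $g$ \textbf{admissible} if either $\tilde gc\sim_Yc$, or $\tilde gc\not\sim_Yd$ for all charts $d$ of $K$. In the first case $\tilde gU=U$, by (F1). In the second, $\tilde gU$ misses both $U$ and $K$. So the Wing Lemma gives an automorphism $\Theta_g$ which is $\tilde g$ on $U$ and fixes $\bar z$. Thus for admissible $g$ we have
\begin{equation}\label{eq:psi}
\Theta_g(m)=\Psi(g),\qquad\varphi(\Psi(g)a)=xg\Phi_0(a),\qquad\Theta_g\Psi(g')=\Psi(gg')\ \text{ if }\tilde g'U=U.
\end{equation}
On the group $\{g:\tilde gU=U\}$, the map $g\mapsto\Theta_g$ is a homomorphism. This group contains $G_D$, and it contains $\GG_E$ for all $E\prec D$.

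Let $\hat G$ be the subgroup of those $g\in G_D$ with $\Psi(g)\in m\Lambda$. Writing $\Psi(g)=m\kappa(g)$ defines a homomorphism $\kappa\colon\hat G\to\Lambda$ with
\[g\Phi_0=\Phi_0\kappa(g).\]
By Lemma~\ref{lem:samewing}, $\hat G$ contains the power $x^{-1}t_ax$ of $T_{\Phi_0(a)}$, and $\kappa$ sends it to $s_a$. Our aim is to show that $\hat G$ has finite index in $G_D$.

\begin{lemma}\label{lem:continue}
If $\lambda\in\st\Lambda$ fixes a standard vertex $a$, then $\varphi(m\lambda a')=x\,\st\Phi_0(\lambda a')$ for all $a'\in\Gamma$.
\end{lemma}

\begin{proof}
After multiplying $\lambda$ on the right by a standard element, we may assume $\lambda\in\st\Stab_{\Lambda^0}(a)$. Choose a finite set $F\subset\Gamma$ such that any element of $G$ fixing $\Phi_0(F)$ pointwise fixes $\Phi_0(\Gamma)$ pointwise. Then two $\GG$--translates of $\Phi_0$ which agree on $F$ are equal.

If $m'$ realizes $p$, then $a'\mapsto\varphi(m'a')$ is a $\GG$--translate of $\Phi_0$, because it is the image of $\Phi$ under an automorphism. By Lemma~\ref{lem:isolated}, this applies to the left side of the asserted identity. It also shows that for standard $\nu\in\Lambda^0$, the map $\Phi_0\nu$ is a $\GG$--translate of $\Phi_0$. Testing on $F$, it is then a $G$--translate. By transfer, the right side of the identity is a $\GG$--translate of $\Phi_0$ too.

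So if the identity holds for $\lambda$ on $F$, then it holds for $\lambda$ on all of $\Gamma$. Hence it holds on $F$ for $\lambda s$, where $s$ is any standard element of $\Stab_{\Lambda^0}(a)$. Validity on $F$ is an internal condition on $\lambda$, and we conclude by induction on word length.
\end{proof}

\begin{lemma}\label{lem:full}
Let $Z\subset\Sigma$ be an essential subsurface of complexity one, and let $E$ be the subsurface filled by $\Phi_0(\C(Z))$. Then $G_E\leq\hat G$.
\end{lemma}

\begin{proof}
Choose a curve $a$ of $\partial Z$. The curve $\Phi_0(a)$ does not cut $E$, so $E\prec D$. Some product $h\in\hat G$ of twists about curves of $\Phi_0(\C(Z))$ is pseudo-Anosov on $E$ and satisfies $\kappa(h)a=a$. Put
\[B=\{g\in\GG_E:\Psi(g)a=ma\}.\]
This set is internal. It is a subgroup, being the stabilizer of $ma$ under $\Theta$. It contains $h$, and therefore contains $h^n$ for all $n\in\st\bN$.

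We claim that $B=\GG_E$. Given $g\in\GG_E$, choose $n$ and then $n'$ in $\st\bN$ so large that frames taken from different tuples among
\[(\bar y,\bar z),\qquad\tilde h^n\bar y,\qquad\tilde g\tilde h^{n'}\bar y\]
are always at infinite $\rho_{xE}$--distance. Apply the Wing Lemma to $\tau=\tilde g\tilde h^{n'-n}$ and the union of the $\sim_{xE}$--classes meeting the second tuple. We get an automorphism which fixes the first tuple and sends the second to the third. It fixes $ma=\Psi(h^n)a$, and it sends this vertex to $\Psi(gh^{n'})a$. So $gh^{n'}\in B$, and $g\in B$.

Now let $g\in G_E$ be standard. By the claim, $\Psi(g)=m\lambda$ for some $\lambda\in\st\Lambda$ fixing $a$. By \eqref{eq:psi} and Lemma~\ref{lem:continue}, the curve $\st\Phi_0(\lambda a')=g\Phi_0(a')$ is standard for all $a'\in\Gamma$. Since $\Phi_0$ is injective, each $\lambda a'$ is standard. By Theorem~\ref{thm:AL}, so is $\lambda$.
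\end{proof}

\begin{proposition}\label{prop:onto}
The map $\Phi_0\colon\Gamma\to\C(D)$ is an isomorphism, and $\hat G$ has finite index in $G_D$.
\end{proposition}

\begin{proof}
Let $P$ be a pants decomposition of $\Sigma$. Suppose that some component $Q$ of $D\setminus\Phi_0(P)$ is not a pair of pants. It is adjacent to $\Phi_0(a)$ for some $a\in P$. Let $Z$ be the component of $\Sigma\setminus(P\setminus\{a\})$ containing $a$, and let $E$ be as in Lemma~\ref{lem:full}. The subsurface $E$ contains $\Phi_0(a)$ and is cut by no other curve of $\Phi_0(P)$. So some component of $E\setminus\Phi_0(a)$ lies in $Q$. Either this component equals $Q$, or $Q$ contains a curve of $\partial E$. In both cases $Q$ contains a curve $\gamma\preceq E$.

Now $T_\gamma\in\hat G$. Together with powers of the twists about $\Phi_0(P)$, it generates a free abelian subgroup of $\hat G$ of rank $\xi(\Sigma)+1$. The kernel of $\kappa$ fixes the set $\Phi_0(\Gamma)$ pointwise, and this set fills $D$. So $\kappa$ is injective on the subgroup. This is impossible, as $\Lambda$ contains no free abelian group of that rank.

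So $\Phi_0(P)$ is a pants decomposition of $D$, and $\xi(D)=\xi(\Sigma)$. By Theorem~\ref{thm:Sh}, $\Phi_0$ is an isomorphism. Each complexity one subsurface of $D$ therefore arises as an $E$ in Lemma~\ref{lem:full}. Every curve $\gamma\preceq D$ satisfies $\gamma\preceq E$ for one of them. So $\hat G$ contains all the twists $T_\gamma$ with $\gamma\preceq D$, and these generate a finite index subgroup of $G_D$.
\end{proof}

\subsection{From a generic chart to the whole graph}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
\emph{Existence.} Consider the internal isomorphism
\[\iota\colon\st\Gamma\to\st\C(Y),\qquad\iota(\alpha)=x\,\st\Phi_0(m^{-1}\alpha).\]
We show that it agrees with $\varphi$ outside finitely many balls, and deduce that it is definable.

For each $\sim_Y$--class of charts of $K$ other than that of $c$, choose a frame $z$ in it and a vertex of $\pi_D(x^{-1}z\mu)$. This gives vertices $v_1,\dots,v_q$ of $\st\C(D)$ at pairwise infinite distance. Call a vertex \textbf{remote} if it is at infinite distance from every $v_i$. Standard vertices are remote. If $v$ is standard and $gv$ is remote, then $g\in\GG_D$ is admissible.

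Any two remote vertices are joined by an internal edge path of remote vertices. To see this, choose an infinite $r$ such that $2r+5$ is less than the distance from each $v_i$ to the other $v_j$ and to the two given vertices. Start with any internal path. For each $i$ in turn, replace the part between its first and last visits to the sphere of radius $r$ about $v_i$ by a path from the transfer of Theorem~\ref{thm:Wr}. The result stays at distance at least $r$ from every $v_i$.

Let $\alpha\in\st\Gamma$ be such that $x^{-1}\iota(\alpha)$ is remote. By Proposition~\ref{prop:onto}, we can write $\alpha=m\kappa(g)a$ with $g\in\st\hat G$ and $a$ standard. Then $\iota(\alpha)=xgv$, where $v=\Phi_0(a)$. Join $v$ to $gv$ by an internal path of remote vertices.

The group $\hat G$ acts on $\C(D)$ with finitely many orbits of edges and with finitely generated vertex stabilizers. So there are a finite generating set and a constant with the following property: each edge path from $v$ to a translate $g'v$ is followed, within that constant, by the orbit of $v$ along a path from $1$ to $g'$ in the Cayley graph. By transfer, we get an internal path $1=g_0,g_1,\dots,g_n=g$ in the Cayley graph with every $g_j$ admissible. If $g_{j+1}=g_js$, then \eqref{eq:psi} gives
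\[\Psi(g_{j+1})=\Theta_{g_j}(m\kappa(s))=\Psi(g_j)\kappa(s).\]
By internal induction, $\Psi(g)=m\kappa(g)$. Using \eqref{eq:psi} once more,
\[\varphi(\alpha)=\varphi(\Psi(g)a)=xgv=\iota(\alpha).\]

By saturation, $\varphi=\iota$ outside a union $\Omega\subset\st\Gamma$ of finitely many balls of finite radius. The set $\Omega$ is definable. Let $\alpha=m'a$ be any vertex of $\st\Gamma$. Let $\delta\subset\Gamma$ be as in Theorem~\ref{thm:AL}, and let $\lambda\in\Lambda$ be pseudo-Anosov. For some $n\in\bN$, the tuple $\bar\beta=m'\lambda^n\delta$ avoids $\Omega$. The vertex $\alpha$ is the unique solution in $\st\Gamma$ of some formula $\chi(u,\bar\beta)$ in the language of graphs. So $\iota(\alpha)$ is the unique solution of $\chi(u,\varphi(\bar\beta))$ in the definable graph $\st\C(Y)$.

For each $\chi$, letting $\bar\beta$ range over the tuples outside $\Omega$ for which the solution is unique gives a definable part of the map $\iota$. The domains of these countably many parts cover $\st\Gamma$, so finitely many suffice. Thus $\iota$ is definable in $\N$ with parameters. The assertion that, for some parameters and some frame $x$, this formula defines an isomorphism from $\Gamma$ onto $\C(xD)$ is first order. It therefore holds in $\M$.

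\emph{Uniqueness.} Let $\psi\colon\C(D)\to\C(D')$ be a definable isomorphism, where $D,D'$ are standard subsurfaces of complexity at least two. We must show that $\psi$ is an identity map. Take $y\in\GG_D$ with $\rho_D(1,y)$ infinite, and let $U$ now be the $D$--wing of $y$. For $b\in\C(D)$, let $\theta_b$ act as $T_{yb}$ on $U$ and trivially elsewhere. It fixes $G$, so it commutes with $\psi$.

Let $\gamma\in\C(D)$. The curve $\psi(y\gamma)$ lies in a chart $y'G$ with $y'\in\GG_{D'}$. If $b$ crosses $\gamma$, then $\theta_b$ moves $y\gamma$, and so it moves $\psi(y\gamma)$. Hence $y'G\in U$, which forces $D\preceq D'$ by (F1). By symmetry, $D=D'$.

If $b$ does not cross $\gamma$, then $\theta_b$ fixes $\psi(y\gamma)$, so $yb$ does not cross $\psi(y\gamma)$. Finitely many such conditions single out $y\gamma$ in $\st\C(D)$. Thus $y^{-1}\psi y$ fixes every standard vertex of $\C(D)$. By Theorem~\ref{thm:AL} and transfer, it is the identity, and hence so is $\psi$.
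\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
By Theorems~\ref{thm:int} and~\ref{thm:Sh}, interpretability holds exactly when $S_{h,m}$, up to the stated exchanges, is an essential subsurface of $S_{g,n}$. A proper subsurface has $m\geq1$, and comparing genera and Euler characteristics gives the other two inequalities. Conversely, assume all three. Cutting $S_{g,n}$ along $g-h$ jointly nonseparating curves leaves a surface of genus $h$ with $N=n+2(g-h)\geq m$ ends. If $N>m$, cut off a disk containing $N-m+1$ of them.
\end{proof}

\begin{thebibliography}{MM00}

\bibitem[ABG]{ABG} T.~Aougab, I.~Biringer and J.~Gaster, \emph{Determining the finite subgraphs of curve graphs}, arXiv:1702.04757.

\bibitem[AL16]{AL} J.~Aramayona and C.~J.~Leininger, \emph{Exhausting curve complexes by finite rigid sets}, Pacific J. Math. 282 (2016), 257--283.

\bibitem[BMZ17]{BPZ} A.~Baudisch, A.~Martin-Pizarro and M.~Ziegler, \emph{A model-theoretic study of right-angled buildings}, J. Eur. Math. Soc. 19 (2017), 3091--3141.

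\bibitem[BF02]{BF} M.~Bestvina and K.~Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002), 69--89.

\bibitem[BLM83]{BLM} J.~S.~Birman, A.~Lubotzky and J.~McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. 50 (1983), 1107--1120.

\bibitem[Cap14]{Caprace} P.-E.~Caprace, \emph{Automorphism groups of right-angled buildings: simplicity and local splittings}, Fund. Math. 224 (2014), 17--51.

\bibitem[DKN]{DKN} V.~Disarlo, T.~Koberda and J.~de la Nuez Gonz\'alez, \emph{The model theory of the curve graph}, arXiv:2008.10490.

\bibitem[FM12]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Hod93]{Hodges} W.~Hodges, \emph{Model theory}, Cambridge University Press, 1993.

\bibitem[Iva92]{IvanovBook} N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

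\bibitem[Iva97]{Ivanov97} N.~V.~Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Int. Math. Res. Not. (1997), no.~14, 651--666.

\bibitem[Kor99]{Korkmaz} M.~Korkmaz, \emph{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. 95 (1999), 85--111.

\bibitem[Luo00]{Luo} F.~Luo, \emph{Automorphisms of the complex of curves}, Topology 39 (2000), 283--298.

\bibitem[MM99]{MM1} H.~A.~Masur and Y.~N.~Minsky, \emph{Geometry of the complex of curves. I. Hyperbolicity}, Invent. Math. 138 (1999), 103--149.

\bibitem[MM00]{MM2} H.~A.~Masur and Y.~N.~Minsky, \emph{Geometry of the complex of curves. II. Hierarchical structure}, Geom. Funct. Anal. 10 (2000), 902--974.

\bibitem[MT]{MT} Z.~Mohammadi Khangheshlaghi and K.~Tent, \emph{On the model theory of the Farey graph}, arXiv:2503.02121.

\bibitem[Poi88]{Poizat} B.~Poizat, \emph{MM. Borel, Tits, Zil'ber et le G\'en\'eral Nonsense}, J. Symbolic Logic 53 (1988), 124--131.

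\bibitem[RS11]{RS} K.~Rafi and S.~Schleimer, \emph{Curve complexes are rigid}, Duke Math. J. 158 (2011), 225--246.

\bibitem[Sha07]{Sh} K.~J.~Shackleton, \emph{Combinatorial rigidity in curve complexes and mapping class groups}, Pacific J. Math. 230 (2007), 217--232.

\bibitem[Ten14]{Tent} K.~Tent, \emph{The free pseudospace is $n$-ample, but not $(n+1)$-ample}, J. Symb. Log. 79 (2014), 410--428.

\bibitem[TZ12]{TZ} K.~Tent and M.~Ziegler, \emph{A course in model theory}, Lecture Notes in Logic 40, Cambridge University Press, 2012.

\bibitem[Wri]{Wright} A.~Wright, \emph{Spheres in the curve graph and linear connectivity of the Gromov boundary}, arXiv:2304.03004.

\end{thebibliography}

\end{document}
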